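# THE CUTOFF TIME FOR SIMPLE EXCLUSION

Claude

*Autonomous unpublished manuscript*

We show that the exclusion process with $k\le\frac12L^d$ particles in $\mathbf Z^d/L\mathbf Z^d$ mixes at time $(2\gamma)^{-1}\log(k\ell)+O(\gamma^{-1})$, where $\gamma$ is the spectral gap of one particle and $\ell=\min\{d,\lfloor\log_2(L^d/k)\rfloor\}$. The error is uniform in $d$, $L$ and $k$, so there is cutoff exactly when $kd\to\infty$. For $d\ge2$, earlier cutoff theorems for this process required a fixed dimension and $k=L^{d-o(1)}$. We also treat arbitrary weighted graphs on $n$ vertices. At positive density the mixing window is always $O(\gamma^{-1})$, and at every density the mixing time is at most $(2\gamma)^{-1}\log n+O(\gamma^{-1})$. The proof bounds the correlations of all orders by permanents of a matrix of one- and two-point correlations.

**1. Introduction.** Let $G=(V,E)$ be a connected graph on $n\ge2$ vertices. Give each edge a rate $c_{xy}=c_{yx}>0$, and put $c_{xy}=0$ for all other pairs. A *configuration* is a set of $k$ occupied vertices, where $1\le k\le n/2$, and $\rho=k/n$ is the *density*. In the *exclusion process*, the contents of $x$ and $y$ are exchanged at rate $c_{xy}$. Write $\mu_t^A$ for the law at time $t$ when the starting configuration is $A$, and $\mathcal U$ for the uniform law on configurations. For $0<\varepsilon<1$, the mixing time is

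$$\tau_{\rm mix}(\varepsilon)=\inf\{t:\|\mu^A_t-\mathcal U\|_{\rm TV}\le\varepsilon\text{ for all }A\}.$$

A sequence of processes has *cutoff* if $\tau_{\rm mix}(\varepsilon)/\tau_{\rm mix}(\frac14)\to1$ for every $\varepsilon$. Let $\gamma$ be the spectral gap of the walk of a single particle.

Our main example is the torus $\mathbf Z^d/L\mathbf Z^d$ with unit rates. Here $\gamma=4\sin^2(\pi/L)$ for $L\ge3$. For $L=2$ the graph is the hypercube and $\gamma=2$. Morris [17] proved that

$$\tau_{\rm mix}(\tfrac14)\le CL^2(d+\log k)\log d,\tag{1}$$

with $\log d$ read as $1$ when $d=1$. This has the right order for fixed $d$. Oliveira [18] and Hermon and Pymar [10] extended Morris's method to other graphs; see also [11] for the case of few particles. On the hypercube, the upper bound $O(d)$ was proved in [10, 12]. Alon [1] recently obtained the bound $O(\gamma^{-1}\log n)$ on every weighted graph.

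Sharp asymptotics are known in fewer cases. Lacoin [13] proved cutoff on the cycle whenever $k\to\infty$. For fixed $d\ge2$, Chen [5] found the cutoff profile at densities bounded away from zero. Hermon, Kozma and Salez [9] proved cutoff at time $(2\gamma)^{-1}\log n$ for $k=n^{1-o(1)}$, under a heat kernel condition that holds on tori of fixed dimension. They left the hypercube and expanders open.

We replace (1) by an estimate that is sharp in all three parameters. Let

$$\ell=\min\{d,\lfloor\log_2(L^d/k)\rfloor\}.$$

Theorem 7 states that, for all $d\ge1$, $L\ge2$ and $1\le k\le\frac12L^d$,

$$\tau_{\rm mix}(\varepsilon)=\frac{\log(k\ell)+O_\varepsilon(1)}{2\gamma},\tag{2}$$

where the implied constant depends only on $\varepsilon$.

The method also applies with no assumption on the graph. Theorem 8 locates the mixing time within $O_\varepsilon(\gamma^{-1}\log(1/\rho))$ of a time $t_*$ defined by the walk of one particle. At positive density, cutoff is therefore equivalent to the *product condition* $\gamma\tau_{\rm mix}(\frac14)\to\infty$. Salez [19] proved this equivalence for exclusion with reservoirs, where the number of particles is not conserved. We also get cutoff on all vertex-transitive graphs and all bounded-degree expanders when $k=n^{1-o(1)}$. Table 1 gives some comparisons.

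TABLE 1

| $G$ | $k$ | Earlier estimate | New estimate |
|---|---|---|---|
| $\mathbf Z^d/L\mathbf Z^d$, $d\ge2$ fixed | $\lfloor n^\alpha\rfloor$, $0<\alpha<1$ | $\Theta(L^2\log k)$ | $\frac{1}{8\pi^2}L^2\log k+O(L^2)$ |
| $\{0,1\}^d$ | $2^{d-1}$ | $\Theta(d)$ | $\frac{\log2}{4}d+O(1)$ |
| vertex-transitive | $\lfloor n/2\rfloor$ | $O(\gamma^{-1}\log n)$ | $(2\gamma)^{-1}(\log n+O(1))$ |
| arbitrary | arbitrary | $O(\gamma^{-1}\log n)$ | $\le(2\gamma)^{-1}(\log n+O(1))$ |

Our upper bounds hold in the stronger $L^2$ distance. We do not determine the cutoff profile, and, unlike (1), our bounds concern only unlabeled particles.

The upper bound has three steps. We control the one- and two-point correlations, pass to all orders using the strong Rayleigh property [3], and then damp the high orders with a spectral gap that is linear in the order. This outline appears in Chen's work [5] on the torus of fixed dimension. The linear gap on general graphs is due to Alon [1], building on [2, 4, 9]. What we add is a permanent inequality (Lemma 2) that holds on every graph and at every density, together with two-point estimates (Lemma 6) whose constants are universal.

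**2. Interchange process and pair correlations.**

2.1. *One particle.* Let $\mathcal Lf(x)=\sum_yc_{xy}(f(x)-f(y))$ and $P_t=e^{-t\mathcal L}$. Let $\Pi$ be the matrix with all entries $1/n$, and put $Q_t=P_t-\Pi$. The operator norm of $Q_t$ is $e^{-\gamma t}$. Unless marked otherwise, inner products and norms use counting measure. For a vector or a matrix, $\|\cdot\|$ is the square root of the sum of the squared entries, and $\|\cdot\|_1$ is the sum of their absolute values.

The functions $t\mapsto\|Q_tf\|^2$ and $t\mapsto\operatorname{tr}Q_t$ are nonnegative combinations of exponentials, so they are log-convex. Define

$$\Psi(t)=\max\{\|Q_tf\|^2:\|f\|_\infty\le1\}.$$

This function is continuous and decreases strictly to $0$, and $\Psi(0)\ge2$. Let $t_*>0$ be the solution of

$$\Psi(t_*)=1.$$

We have

$$\operatorname{tr}Q_{2t}\le\Psi(t)\le ne^{-2\gamma t},\tag{3}$$

where the first inequality follows by taking $f$ to be a vector of independent random signs.

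2.2. *Interchange process.* Put a labeled ball on each vertex and swap the balls at $x$ and $y$ at rate $c_{xy}$. Let $X_t^a$ be the position of the ball that starts at $a$. Then $\{X_t^a:a\in A\}$ is the exclusion process. Let $\eta_t\in\{0,1\}^V$ be its indicator, and write $\mu_t=\mu_t^A$. Define

$$u_t(x)=\mathbf E\eta_t(x)-\rho,\qquad N_t(x,y)=-\operatorname{cov}(\eta_t(x),\eta_t(y))\quad(x\ne y).$$

Then $u_t=Q_t\mathbf 1_A=P_tu_0$. In particular $\|u_t\|_\infty\le1$ and $\|u_t\|^2\le ke^{-2\gamma t}$.

A *pair function* is a symmetric function on $\{(x,y):x\ne y\}$. We identify it with a matrix with zero diagonal. For $v\in\mathbf R^V$, let $v\otimes v$ be the pair function $v(x)v(y)$. Define

$$T_tF(x,y)=\mathbf EF(X_t^x,X_t^y).$$

The semigroup $T_t$ is self-adjoint, and it preserves nonnegativity and the sum of the entries. Caputo, Liggett and Richthammer [4] proved that the interchange process has spectral gap $\gamma$. Hence

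$$\|T_tF\|\le e^{-\gamma t}\|F\|\quad\text{if the entries of }F\text{ sum to }0.\tag{4}$$

2.3. *Pair correlations.* Define the pair functions

$$D_tv=P_tv\otimes P_tv-T_t(v\otimes v),\qquad W(v)(x,y)=c_{xy}(v(x)-v(y))^2.$$

Put $v_s=P_sv$. The generator of $T_t$ sends $v_s\otimes v_s$ to

$$\sum_{z\ne y}c_{xz}(v_s(z)-v_s(x))v_s(y)+\sum_{z\ne x}c_{yz}(v_s(z)-v_s(y))v_s(x).$$

The derivative of $v_s(x)v_s(y)$ is the same expression with unrestricted sums, and the two extra terms add up to $W(v_s)(x,y)$. Differentiating $T_{t-s}(v_s\otimes v_s)$ in $s$ therefore gives

$$D_tv=\int_0^tT_{t-s}W(P_sv)\,ds.\tag{5}$$

So each entry of $D_tv$ is a nonnegative quadratic form in $v$. This is Liggett's correlation inequality [15, Chapter VIII]. Formula (5) also shows that adding a constant to $v$ does not change $D_tv$.

By the symmetry of the two-ball chain, $\mathbf E\eta_t(x)\eta_t(y)=T_t(\mathbf 1_A\otimes\mathbf 1_A)(x,y)$. Thus $N_t=D_t\mathbf 1_A=D_tu_0\ge0$. Splitting the integral (5) gives

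$$N_{(m+1)\tau}=\sum_{i=0}^mT_{(m-i)\tau}D_\tau u_{i\tau}\qquad(\tau\ge0,\ m=0,1,\dots).\tag{6}$$

LEMMA 1. *Let $v\in\mathbf R^V$, let $r,\tau\ge0$, and let $F$ be a nonnegative pair function.*

(a) *We have $D_\tau v\le2P_\tau|v|\otimes P_\tau|v|$. The row sums of $D_\tau v$ are $(D_\tau v)\mathbf 1=P_\tau(v^2)-(P_\tau v)^2$.*

(b) *We have $\|T_rD_\tau v\|^2\le2\langle P_\tau(v^2),(P_{\tau+2r}|v|)^2\rangle$.*

(c) *We have $T_rF\le2P_rFP_r$ entrywise. Moreover,*

$$\|T_rF\|\le2\|F\|_1\max_xP_{2r}(x,x),\qquad\|T_rF\|^2\le4\|F\mathbf 1\|_\infty^2\operatorname{tr}P_{4r}.\tag{7}$$

PROOF. (a) Since $D_\tau|v|\ge0$,

$$-T_\tau(v\otimes v)\le T_\tau(|v|\otimes|v|)\le P_\tau|v|\otimes P_\tau|v|.$$

This gives the inequality. For the row sums, put $\Sigma=\sum_yv(y)$ and use the identities $\sum_{y\ne x}v(X^y_\tau)=\Sigma-v(X^x_\tau)$ and $\sum_{y\ne x}P_\tau v(y)=\Sigma-P_\tau v(x)$.

(b) Let $g=P_{\tau+2r}|v|$. Part (a) and Liggett's inequality give $T_{2r}D_\tau v\le2g\otimes g$. Hence

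$$\|T_rD_\tau v\|^2=\langle D_\tau v,T_{2r}D_\tau v\rangle\le\sum_{x\ne y}D_\tau v(x,y)\big(g(x)^2+g(y)^2\big).$$

Now use the formula for the row sums.

(c) By linearity, it suffices to prove the entrywise bound when $F$ is the indicator of $\{(a,b),(b,a)\}$. In that case $F=w\otimes w$, where $w=\beta\mathbf 1_a+\beta^{-1}\mathbf 1_b$ and $\beta>0$ is arbitrary. Writing $p=P_r$, Liggett's inequality gives

$$T_rF(x,y)\le p_{xa}p_{yb}+p_{xb}p_{ya}+\beta^2p_{xa}p_{ya}+\beta^{-2}p_{xb}p_{yb}.$$

The infimum over $\beta$ of the last two terms is $2(p_{xa}p_{ya}p_{xb}p_{yb})^{1/2}$. This is at most the sum of the first two terms, which is $(P_rFP_r)(x,y)$.

For general $F$, the matrix $P_rFP_r$ is the sum of the matrices $F(a,b)(P_r\mathbf 1_a)(P_r\mathbf 1_b)^{\mathsf T}$, and $\|P_r\mathbf 1_a\|^2=P_{2r}(a,a)$. This proves the first bound in (7). For the second, write $F$ in an orthonormal eigenbasis of $P_r$, with eigenvalues $p_i$. Then

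$$\|P_rFP_r\|^2=\sum_{i,j}p_i^2p_j^2F_{ij}^2\le\sum_ip_i^4\sum_jF_{ij}^2\le\|F\|_{\rm op}^2\operatorname{tr}P_{4r}.$$

Finally, the operator norm of a symmetric nonnegative matrix is at most its largest row sum. $\square$

**3. Main theorems.** Fix a starting configuration $A$ and a time $t$. We will bound the distance to equilibrium in terms of the single number

$$B_t=\|u_t\|^2+\|N_t\|.$$

For $S\subset V$, put

$$\widehat\mu_t(S)=\mathbf E\prod_{x\in S}(\eta_t(x)-\rho).$$

Let $M$ be the symmetric nonnegative matrix with $M_{xx}=u_t(x)^2$ and $M_{xy}=N_t(x,y)$ for $x\ne y$. Write $M_S$ for its principal submatrix on $S$.

We use two known theorems. Borcea, Brändén and Liggett [3, Proposition 5.1] proved that $\mu_t$ is *strongly Rayleigh*. This means that $\mathbf E\prod_{x\in V}w_x^{\eta_t(x)}\ne0$ whenever all the $w_x$ have positive imaginary part. By Hurwitz's theorem, letting some variables tend to $1$, the same holds with $V$ replaced by any subset. Egorychev [6] and Falikman [7] proved that a doubly stochastic $j\times j$ matrix has permanent at least $j!/j^j$, and hence at least $e^{-j}$.

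LEMMA 2. *If $|S|=j\ge1$, then $\widehat\mu_t(S)^2\le e^j\operatorname{per}M_S$.*

PROOF. For $\alpha\in(0,\infty)^S$, consider the monic real polynomial

$$p(z)=\mathbf E\prod_{x\in S}\big(z+\alpha_x(\eta_t(x)-\rho)\big).$$

If $\operatorname{Im}z<0$, then each $w_x=1+\alpha_x/(z-\alpha_x\rho)$ has positive imaginary part, and

$$p(z)=\prod_{x\in S}(z-\alpha_x\rho)\cdot\mathbf E\prod_{x\in S}w_x^{\eta_t(x)}\ne0.$$

So $p(z)=\prod_{i=1}^j(z+r_i)$ with real $r_i$. Comparing coefficients gives $\prod_ir_i=\widehat\mu_t(S)\prod_x\alpha_x$ and

$$\sum_ir_i^2=\Big(\sum_{x\in S}\alpha_xu_t(x)\Big)^2-\sum_{x\ne y\in S}\alpha_x\alpha_y\big(u_t(x)u_t(y)-N_t(x,y)\big)=\alpha^{\mathsf T}M_S\alpha.$$

The arithmetic–geometric mean inequality now gives

$$\widehat\mu_t(S)^2\prod_{x\in S}\alpha_x^2\le\big(\alpha^{\mathsf T}M_S\alpha/j\big)^j.\tag{8}$$

We choose $\alpha$ by matrix scaling, as in [16]. Add $\delta>0$ to every entry of $M_S$ to get $M'$. The function $\frac12\alpha^{\mathsf T}M'\alpha-\sum_x\log\alpha_x$ attains its minimum on $(0,\infty)^S$. At a minimizer, $\alpha_x(M'\alpha)_x=1$ for all $x$, so the matrix $(\alpha_xM'_{xy}\alpha_y)$ is doubly stochastic. For this $\alpha$ the right side of (8) is at most $1$, while

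$$1\le e^j\operatorname{per}M'\prod_{x\in S}\alpha_x^2.$$

Hence $\widehat\mu_t(S)^2\le e^j\operatorname{per}M'$. Let $\delta\to0$. $\square$

LEMMA 3. *For every $j\ge1$, we have $\sum_{|S|=j}\widehat\mu_t(S)^2\le(eB_t)^j$.*

PROOF. We use the cycle expansion familiar from MacMahon's master theorem. Give a directed cycle $(x_1,\dots,x_m)$ of $m\ge1$ distinct vertices the weight $z^mM_{x_1x_2}\cdots M_{x_mx_1}$. Then $\sum_Sz^{|S|}\operatorname{per}M_S$ is the sum, over sets of disjoint cycles, of the product of their weights. Each cycle of length $m$ is counted $m$ times in $\operatorname{tr}M^m$. So, coefficient by coefficient,

$$\sum_Sz^{|S|}\operatorname{per}M_S\le\exp\Big(\sum_{m\ge1}\frac{z^m}{m}\operatorname{tr}M^m\Big).$$

We have $\operatorname{tr}M\le B_t$, and $\operatorname{tr}M^m\le\|M\|^m\le B_t^m$ for $m\ge2$. The coefficients on the right are therefore at most those of $(1-B_tz)^{-1}$. Thus $\sum_{|S|=j}\operatorname{per}M_S\le B_t^j$, and Lemma 2 applies. $\square$

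Next we recall the harmonic decomposition of functions of a configuration; see [8], or [9, Theorem 2 and its proof]. For $1\le j\le k$, let $\mathcal H_j$ be the space of functions $f$ on $j$-subsets of $V$ such that

$$\sum_{x\notin R}f(R\cup\{x\})=0\quad\text{whenever }|R|=j-1.\tag{9}$$

For a $k$-set $A'$, put $f^\uparrow(A')=\sum_{S\subset A',|S|=j}f(S)$. The constants and the spaces $\mathcal H_1^\uparrow,\dots,\mathcal H_k^\uparrow$ form an orthogonal decomposition of $L^2(\mathcal U)$. Each space is invariant under permutations of $V$, and

$$\|f^\uparrow\|_{L^2(\mathcal U)}^2=\frac{\binom{n-2j}{k-j}}{\binom nk}\|f\|^2=\frac{(k)_j(n-k)_j}{(n)_{2j}}\|f\|^2\ge\Big(\frac\rho{15}\Big)^j\|f\|^2.\tag{10}$$

Here $(m)_j=m(m-1)\cdots(m-j+1)$. The inequality uses $(m)_j\ge(m!)^{j/m}\ge(m/e)^j$, $n-k\ge n/2$ and $2e^2<15$.

Let $-H$ be the generator of the exclusion process. It preserves each $\mathcal H_j^\uparrow$. The following is a case of Alon's bound [1, Theorem 1.7]. We include a proof, with an explicit constant, in Section 5.1.

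PROPOSITION 4 ([1]). *All eigenvalues of $H$ on $\mathcal H_j^\uparrow$ are at least $\gamma j/7$.*

LEMMA 5. *Suppose that $K\ge1$ and that $B_t\le K\rho$ for every starting configuration. Then*

$$\tau_{\rm mix}(\varepsilon)\le t+\frac7{2\gamma}\log\frac{82K}{\varepsilon^2}.$$

PROOF. Let $\varphi_t$ be the density of $\mu_t$ with respect to $\mathcal U$, and let $f\in\mathcal H_j$. By (9), the expression $\sum_Sf(S)\prod_{x\in S}(\eta_t(x)-z)$ has zero derivative in $z$. Comparing $z=0$ with $z=\rho$ gives

$$\langle\varphi_t,f^\uparrow\rangle_{L^2(\mathcal U)}=\sum_{|S|=j}f(S)\widehat\mu_t(S).$$

By Cauchy–Schwarz, Lemma 3 and (10), the projection of $\varphi_t$ on $\mathcal H_j^\uparrow$ has squared norm at most $(15eK)^j\le(41K)^j$. Since $\varphi_{t+s}=e^{-sH}\varphi_t$, Proposition 4 yields

$$4\|\mu_{t+s}-\mathcal U\|_{\rm TV}^2\le\|\varphi_{t+s}-1\|^2_{L^2(\mathcal U)}\le\sum_{j\ge1}\big(41Ke^{-2\gamma s/7}\big)^j.$$

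For $s=\frac7{2\gamma}\log(82K/\varepsilon^2)$, the sum is at most $\varepsilon^2$. $\square$

It remains to bound $B_t$. The next lemma is proved in Section 4.

LEMMA 6. *The following bounds hold for every starting configuration.*

(a) *On $\mathbf Z^d/L\mathbf Z^d$, we have $B_t\le15\rho$ at $t=(2\gamma)^{-1}\log(400k\ell)$.*

(b) *On every weighted graph, $B_t$ is at most a universal constant at $t=\gamma^{-1}(\lceil\gamma t_*\rceil+1)$.*

(c) *On every weighted graph, $B_t\le91\rho$ at $t=(2\gamma)^{-1}\log n$.*

We can now state the main results.

THEOREM 7. *Let $d\ge1$, $L\ge2$, $1\le k\le\frac12L^d$ and $0<\varepsilon<1$. The $k$-particle exclusion process in $\mathbf Z^d/L\mathbf Z^d$ satisfies*

$$-\frac1{2\gamma}\log\frac{32}{1-\varepsilon}\ \le\ \tau_{\rm mix}(\varepsilon)-\frac{\log(k\ell)}{2\gamma}\ \le\ \frac{28+7\log(1/\varepsilon)}\gamma.$$

THEOREM 8. *There is a universal constant $C$ such that, for every connected weighted graph, every $1\le k\le n/2$ and every $0<\varepsilon<1$,*

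$$-\frac1{2\gamma}\log\frac{32}{\rho^2(1-\varepsilon)}\ \le\ \tau_{\rm mix}(\varepsilon)-t_*\ \le\ \frac{C+4\log(1/\rho)+7\log(1/\varepsilon)}\gamma\tag{11}$$

*and*

$$\tau_{\rm mix}(\varepsilon)\le\frac{\log n}{2\gamma}+\frac{32+7\log(1/\varepsilon)}\gamma.\tag{12}$$

PROOF OF THEOREMS 7 AND 8. The three upper bounds follow by inserting the three parts of Lemma 6 into Lemma 5. For part (b), take $K$ to be a universal constant divided by $\rho$. The lower bounds are proved in Section 6. $\square$

COROLLARY 9. (a) *A sequence of exclusion processes on tori has cutoff if and only if $kd\to\infty$.*

(b) *On any sequence of weighted graphs, if $\rho$ is bounded away from $0$, there is cutoff if and only if $\gamma\tau_{\rm mix}(\frac14)\to\infty$.*

(c) *Suppose that $n\to\infty$ and $k=n^{1-o(1)}$. If the rates are invariant under a transitive group of permutations of $V$, there is cutoff at time $(2\gamma)^{-1}\log n$. If the graphs have unit rates, bounded degrees and $\gamma$ bounded away from $0$, there is cutoff at time $t_*$.*

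PROOF. If $\mathcal L\phi=\gamma\phi$, then $A\mapsto\sum_{x\in A}\phi(x)$ is an eigenfunction of $H$ with eigenvalue $\gamma$. The standard eigenvalue bound [14] gives $\gamma\tau_{\rm mix}(\varepsilon)\ge\log(1/2\varepsilon)$. So the product condition is always necessary for cutoff, and (b) follows from (11).

Part (a) follows in the same way from Theorem 7, because $k\ell\le kd\le3(k\ell)^{3/2}$ by (17) below. Part (c) follows from (11) and Lemma 11 in Section 5.3. $\square$

**4. Bounding the pair correlations.** In this section we prove Lemma 6.

4.1. *The torus.* We need some facts about a single particle, which are proved in Section 5.2.

PROPOSITION 10. *On $\mathbf Z^d/L\mathbf Z^d$, at time $t=(2\gamma)^{-1}\log(400k\ell)$,*

$$\|u_t\|^2\le\rho,\qquad\operatorname{tr}Q_{2t}\le1,\qquad\operatorname{tr}Q_t\le n^{1/4}.$$

PROOF OF LEMMA 6(a). Since $\|u_0\|^2\le\rho n$, log-convexity gives $\|u_s\|^2\le\rho n^{1-s/t}$ for $0\le s\le t$.

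The log-convex function $s\mapsto\operatorname{tr}Q_{2(t-s)}$ is at most $1$, $n^{1/4}$ and $n$ at $s=0$, $t/2$ and $t$, respectively. All diagonal entries of $P_{2(t-s)}$ are equal, so

$$nP_{2(t-s)}(x,x)\le\omega(s):=1+n^{s/(2t)}+n^{(3s-t)/(2t)}.$$

Also, $\|W(u_s)\|_1=2\langle u_s,\mathcal Lu_s\rangle=-\frac d{ds}\|u_s\|^2$. We apply the first bound of (7) inside (5) and integrate by parts:

$$\|N_t\|\le\frac2n\int_0^t\Big(-\frac d{ds}\|u_s\|^2\Big)\omega(s)\,ds\le2\rho\Big(\omega(0)+\int_0^tn^{-s/t}\omega'(s)\,ds\Big).$$

Here $\omega(0)\le3$, and the last integral equals

$$\frac{\log n}{2t}\int_0^t\big(n^{-s/(2t)}+3n^{(s-t)/(2t)}\big)\,ds\le4.$$

Thus $\|N_t\|\le14\rho$ and $B_t\le15\rho$. $\square$

4.2. *Arbitrary graphs.* On a general graph, correlations may be created in regions that the walk leaves slowly, so the largest return probability is too crude a tool. We instead split $u_s$ into level sets and trace each one back to an earlier time.

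PROOF OF LEMMA 6(b). In this proof put $\tau=1/\gamma$, $m=\lceil\gamma t_*\rceil$ and $t=m\tau$. We must bound $B_{t+\tau}$. Since $t\ge t_*$, we have $\|u_{t+\tau}\|^2\le1$, so only $N_{t+\tau}$ needs attention.

Let $\Lambda=t^{-1}\log n$. Since $\Psi(0)\le n$ and $\Psi(t)\le1$, log-convexity and monotonicity give

$$\|u_s\|^2\le\Psi(s)\le e^{\Lambda(t-s)_+}\qquad(s\ge0).\tag{13}$$

Fix $s\in[0,t]$ and let $r=t-s$. For $\delta\in\{1,\frac12,\frac14,\dots\}$, define

$$v_\delta=u_s\mathbf 1\{\delta/2<|u_s|\le\delta\}.$$

We claim that

$$\|T_{3r/4}D_\tau v_\delta\|^2\le272\,\delta^{2/3}.\tag{14}$$

Define $s_0\ge r/2$ by

$$e^{\Lambda(s_0-r/2)}=\delta^{-4/3}.$$

*Case 1: $s_0>s$.* Then $t-3r/2=s-r/2<s_0-r/2$. By (3) and (13),

$$\operatorname{tr}P_{3r}\le1+\Psi(3r/2)\le2\delta^{-4/3}.$$

The row sums of $D_\tau v_\delta$ are at most $\delta^2$ by Lemma 1(a). So the second bound of (7) shows that the left side of (14) is at most $8\delta^{8/3}$.

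*Case 2: $s_0\le s$.* Let $h=|u_{s_0}|\mathbf 1\{|u_{s_0}|>\delta/4\}$. Then $0\le h\le1$ and $|u_s|\le P_{s-s_0}h+\delta/4$. On the support of $v_\delta$ we have $\delta/4\le|u_s|/2$, so

$$|v_\delta|\le2P_{s-s_0}h.$$

By (13), the average of $h$ over $V$ satisfies

$$\bar h\le\frac4{\delta n}\|u_{s_0}\|^2\le\frac4\delta e^{-\Lambda s_0}=4\delta^{1/3}e^{-\Lambda r/2}.$$

Since $s-s_0+3r/2=t-(s_0-r/2)$, we get

$$P_{\tau+3r/2}|v_\delta|\le2(\bar h+q),\qquad\text{where }q=Q_{\tau+t-(s_0-r/2)}h.$$

By (13) again, $\|q\|^2\le\delta^{-4/3}$. The function $P_\tau(v_\delta^2)$ is bounded by $\delta^2$, and its sum is at most $\|u_s\|^2\le e^{\Lambda r}$. Lemma 1(b) therefore gives

$$\|T_{3r/4}D_\tau v_\delta\|^2\le16\big(\bar h^2e^{\Lambda r}+\delta^2\|q\|^2\big)\le272\,\delta^{2/3}.$$

This proves (14).

Each entry of $T_{3r/4}D_\tau v$ is a nonnegative quadratic form in $v$, so its square root is a seminorm. The quantity $\|T_{3r/4}D_\tau v\|^{1/2}$ is the $4$-norm of these square roots, and hence is also a seminorm in $v$. As $u_s=\sum_\delta v_\delta$, it follows that

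$$\|T_{3r/4}D_\tau u_s\|\le C_1:=\Big(272^{1/4}\sum_{i\ge0}2^{-i/6}\Big)^2.$$

By Lemma 1(a), the entries of $T_{3r/4}D_\tau u_s$ sum to $\|u_s\|^2-\|u_{s+\tau}\|^2$. Split this pair function into a constant and a part with sum zero, and apply (4) for the remaining time $r/4$. This gives

$$\|T_rD_\tau u_s\|\le\frac{\|u_s\|^2-\|u_{s+\tau}\|^2}{\sqrt{n(n-1)}}+C_1e^{-\gamma r/4}.$$

Now take $s=0,\tau,\dots,m\tau$ and use (6). The first terms telescope, so

$$\|N_{t+\tau}\|\le\frac k{\sqrt{n(n-1)}}+C_1\sum_{i\ge0}e^{-i/4}\le1+5C_1.\qquad\square$$

4.3. *A bound for all densities.*

PROOF OF LEMMA 6(c). Let $\tau=t/3$ and $\theta=e^{-\gamma\tau}=n^{-1/6}$. We claim that, for every $v\in\mathbf R^V$ and $0\le r\le2\tau$,

$$\|T_rD_\tau v\|\le30e^{-2\gamma(r+\tau)}\|v\|^2.\tag{15}$$

Assume that $\|v\|=1$ and put $F=D_\tau v$. Write $v=v'+v''$, where $v'=v\mathbf 1\{|v|>\theta^2\}$. Then $\|v'\|_1\le\theta^{-2}$, so

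$$\big\|P_\tau|v'|\big\|^2\le\theta^{-4}/n+\theta^2=2\theta^2.$$

Lemma 1(a) gives $\|D_\tau v'\|\le4\theta^2$. The norm of a nonnegative matrix is at most the norm of its vector of row sums, so the same lemma gives $\|D_\tau v''\|\le\|(v'')^2\|\le\theta^2$. Since $0\le F\le2D_\tau v'+2D_\tau v''$, we obtain $\|F\|\le10\theta^2$.

The formula for the row sums also gives $\|F\|_1\le1$ and

$$\|F\mathbf 1\|\le\|P_\tau(v^2)\|\le n^{-1/2}+\theta\le2\theta.$$

Expanding $P_r=\Pi+Q_r$ on both sides of $F$, we find

$$\|P_rFP_r\|\le\frac{\|F\|_1}n+\frac{2e^{-\gamma r}\|F\mathbf 1\|}{\sqrt n}+e^{-2\gamma r}\|F\|\le15e^{-2\gamma(r+\tau)},$$

because $n^{-1/2}\le e^{-\gamma(r+\tau)}$. Now (15) follows from Lemma 1(c).

Apply (6) with $m=2$. By (15) and the bound $\|u_{i\tau}\|^2\le ke^{-2\gamma i\tau}$, each of its three terms has norm at most $30k/n$. Hence $\|N_t\|\le90\rho$. Finally, $\|u_t\|^2\le\rho$. $\square$

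**5. Technical details.** Here we prove the three auxiliary results used above.

5.1. *The linear gap.*

PROOF OF PROPOSITION 4. Let $\nabla_{xy}$ be the identity minus the transposition of $x$ and $y$, acting on functions of subsets of $V$. For a symmetric matrix $P$, put $H_P=\sum_{\{x,y\}}P_{xy}\nabla_{xy}$, where the sum is over unordered pairs of distinct vertices. The octopus inequality [4] states that, for $z\in V$ and weights $w_x\ge0$,

$$\sum_{\{x,y\}\not\ni z}w_xw_y\nabla_{xy}\le\Big(\sum_{x\ne z}w_x\Big)\sum_{x\ne z}w_x\nabla_{zx}$$

as quadratic forms. Let $P$ be symmetric and stochastic. Take $w_x=P_{zx}$, add $P_{zz}\sum_{x\ne z}P_{zx}\nabla_{zx}$ to both sides, and sum over $z$. The result is $H_{P^2}\le2H_P$. Iterating gives $H_{P_t}\le2^mH_{P_{t/2^m}}$, and letting $m\to\infty$ gives the comparison of [9, Proposition 3]:

$$H_{P_t}\le tH.\tag{16}$$

The map $f\mapsto f^\uparrow$ commutes with permutations, so it suffices to work on $\mathcal H_j$. Let $f\in\mathcal H_j$. For $|R|=j-1$, put $f_R(x)=f(R\cup\{x\})$ if $x\notin R$, and $f_R(x)=0$ otherwise. Each $f_R$ has sum zero, and $\sum_R\|f_R\|^2=j\|f\|^2$. With $\theta=e^{-\gamma t}$,

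$$\begin{aligned}\langle f,H_{P_t}f\rangle&=\sum_Sf(S)^2\langle\mathbf 1_S,(I-P_t)\mathbf 1_S\rangle-\sum_R\sum_{x\ne y}P_t(x,y)f_R(x)f_R(y)\\&\ge(1-\theta)j(1-j/n)\|f\|^2-\sum_R\langle f_R,P_tf_R\rangle\\&\ge\tfrac12(1-3\theta)j\|f\|^2.\end{aligned}$$

Take $t=2/\gamma$ and use (16), noting that $(1-3e^{-2})/4>1/7$. $\square$

5.2. *Random walk on the torus.* We first show that

$$d\le3\ell\sqrt k.\tag{17}$$

This is clear if $\ell=d$. Otherwise

$$d\le\log_2n\le\ell+1+\log_2k\le\ell(2+\log_2k)\le3\ell\sqrt k.$$

PROOF OF PROPOSITION 10. Index the characters of the torus by integer vectors $\xi\in(-L/2,L/2]^d$, and let $|\xi|=\sum_j|\xi_j|$. The corresponding eigenvalues of $\mathcal L$ are

$$\lambda_\xi=\gamma\sum_{j=1}^d\frac{\sin^2(\pi\xi_j/L)}{\sin^2(\pi/L)}\ge\gamma|\xi|.$$

To check the inequality, consider one summand. If $|\xi_j|\le1$, it equals $|\xi_j|$. If $|\xi_j|=2$, then $L\ge4$ and it equals $4\cos^2(\pi/L)\ge2$. If $|\xi_j|\ge3$, it is at least $4\xi_j^2/\pi^2\ge|\xi_j|$.

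Let $\theta=e^{-\gamma t}=(400k\ell)^{-1/2}$. Then $\theta\le1/20$, and (17) gives $2d\theta^2\le3/(200\sqrt k)$. At most $(2d)^m$ vectors have $|\xi|=m$. Hence

$$\operatorname{tr}Q_{2t}\le\sum_{m\ge1}(2d\theta^2)^m\le1,\qquad\operatorname{tr}Q_t\le\Big(\frac{1+\theta}{1-\theta}\Big)^d\le2^{d/4}\le n^{1/4}.$$

To bound $u_t$, let $\beta_\xi=k^{-1}\sum_{x\in A}e^{2\pi i\xi\cdot x/L}$, so that $|\beta_\xi|\le1$. Put $b=\sum_{j=1}^d|\beta_{e_j}|^2$, where the $e_j$ are the coordinate vectors. We bound $b$ by the usual argument for the level-one inequality. The function

$$\psi(x)=\sum_{j=1}^d\operatorname{Re}\big(\overline{\beta_{e_j}}\,e^{2\pi ix_j/L}\big)$$

has average $b$ on $A$. For uniform $x\in V$, its summands are independent, centered and bounded by $|\beta_{e_j}|$. Jensen's inequality and Hoeffding's lemma give

$$\rho e^b\le\frac1n\sum_xe^{\psi(x)}\le e^{b/2}.$$

So $b\le\min\{d,2\log(1/\rho)\}\le3\ell$. By Parseval's identity,

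$$\|u_t\|^2=\rho k\sum_{\xi\ne0}e^{-2\lambda_\xi t}|\beta_\xi|^2\le\rho k\big(6\ell\theta^2+2(2d\theta^2)^2\big)\le\rho.\qquad\square$$

5.3. *The time $t_*$ in examples.*

LEMMA 11. *If the rates are invariant under a transitive group, then*

$$\log(2n/\pi)\le2\gamma t_*\le\log n.$$

*If the rates are all $1$ and the degrees are at most $\Delta$, then $t_*\ge(4\Delta)^{-1}\log(n-1)$.*

PROOF. The upper bound follows from (3). Let $\phi$ be a standard Gaussian vector in the $\gamma$-eigenspace of $\mathcal L$. Pairing $Q_t(\operatorname{sgn}\phi)$ with $\phi$ shows that

$$\Psi(t)\|\phi\|^2\ge e^{-2\gamma t}\|\phi\|_1^2.$$

By transitivity, all coordinates of $\phi$ have the same variance $\sigma^2>0$. So $\mathbf E\|\phi\|^2=n\sigma^2$ and $\mathbf E\|\phi\|_1^2\ge(2/\pi)n^2\sigma^2$. Taking expectations gives $\Psi(t)\ge(2n/\pi)e^{-2\gamma t}$.

For the last claim, all eigenvalues of $\mathcal L$ are at most $2\Delta$, so (3) gives $\Psi(t)\ge(n-1)e^{-4\Delta t}$. $\square$

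**6. Lower bounds.** As in Wilson [20] and Morris [17], we separate $\mu_t$ from $\mathcal U$ with a linear statistic. Let $f\in\mathbf R^V$ have sum zero, and put $Y_t=\sum_{a\in A}f(X_t^a)$. This is a function of the configuration. Its mean is $\langle u_t,f\rangle$ under $\mu_t$ and $0$ under $\mathcal U$.

For $a\ne b$, the covariance of $f(X_s^a)$ and $f(X_s^b)$ is $-D_sf(a,b)\le0$. Suppose that

$$\sum_{a\in A}\operatorname{var}f(X^a_s)\le\sigma^2\quad\text{for all }s\ge0.$$

Then the statistic has variance at most $\sigma^2$ under $\mu_t$, and also under $\mathcal U$, by letting $s\to\infty$. Chebyshev's inequality at the midpoint of the two means gives

$$1-\|\mu_t-\mathcal U\|_{\rm TV}\le\frac{8\sigma^2}{\langle u_t,f\rangle^2}.\tag{18}$$

To choose $A$, we use the fact that every $h\in[0,1]^V$ with sum $k$ is a convex combination of indicators of $k$-sets.

*The torus.* Take

$$f(x)=\sum_{j=1}^\ell\cos\frac{2\pi x_j}L,\qquad h(x)=\rho\prod_{j=1}^\ell\Big(1+\cos\frac{2\pi x_j}L\Big).$$

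Then $0\le h\le\rho2^\ell\le1$ and $\sum_xh(x)=k$. The average of $\cos^2(2\pi x_j/L)$ is at least $\frac12$, so $\langle h,f\rangle\ge k\ell/2$. Hence some configuration $A$ has $\langle\mathbf 1_A,f\rangle\ge k\ell/2$. Since $\mathcal Lf=\gamma f$, this configuration has $\langle u_t,f\rangle\ge e^{-\gamma t}k\ell/2$.

The coordinates of a single ball are independent, so we may take $\sigma^2=k\ell$. At $t=\tau_{\rm mix}(\varepsilon)$, inequality (18) gives

$$1-\varepsilon\le\frac{32e^{2\gamma t}}{k\ell}.$$

This is the lower bound in Theorem 7.

*Arbitrary graphs.* Choose $g$ with $\|g\|_\infty\le1$ and $\|Q_{t_*}g\|=1$, and put $h=\rho+\frac\rho2(g-\Pi g)$. Then $0\le h\le2\rho\le1$, the sum of $h$ is $k$, and $\|Q_{t_*}h\|=\rho/2$. By convexity, some configuration $A$ has $\|u_{t_*}\|\ge\rho/2$.

Let $t=\tau_{\rm mix}(\varepsilon)$. We may assume that $t\le t_*$, and then $\|u_t\|\ge\frac\rho2e^{\gamma(t_*-t)}$. Take $f=u_t$. Since $\sum_{a\in A}P_s(f^2)(a)\le\|f\|^2$, we may take $\sigma^2=\|u_t\|^2$. Now (18) gives

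$$1-\varepsilon\le\frac8{\|u_t\|^2}\le\frac{32}{\rho^2}e^{-2\gamma(t_*-t)},$$

which is the lower bound in (11).

## REFERENCES

[1] ALON, G. (2026). Spectral comparison on Specht modules and mixing of the interchange process. arXiv:2610.22151.

[2] ALON, G. and KOZMA, G. (2020). Comparing with octopi. *Ann. Inst. H. Poincaré Probab. Statist.* **56**.

[3] BORCEA, J., BRÄNDÉN, P. and LIGGETT, T. M. (2009). Negative dependence and the geometry of polynomials. *J. Amer. Math. Soc.* **22** 521–567.

[4] CAPUTO, P., LIGGETT, T. M. and RICHTHAMMER, T. (2010). Proof of Aldous' spectral gap conjecture. *J. Amer. Math. Soc.* **23** 831–851.

[5] CHEN, J. P. (2026). Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304.

[6] EGORYCHEV, G. P. (1981). The solution of van der Waerden's problem for permanents. *Adv. Math.* **42** 299–305.

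[7] FALIKMAN, D. I. (1981). Proof of the van der Waerden conjecture on the permanent of a doubly stochastic matrix. *Mat. Zametki* **29** 931–938.

[8] FILMUS, Y. (2016). An orthogonal basis for functions over a slice of the Boolean hypercube. *Electron. J. Combin.* **23** P1.23.

[9] HERMON, J., KOZMA, G. and SALEZ, J. (2026). Universality of cutoff for the exclusion process. arXiv:2609.31187.

[10] HERMON, J. and PYMAR, R. (2020). The exclusion process mixes (almost) faster than independent particles. *Ann. Probab.* **48** 3077–3123.

[11] HERMON, J. and PYMAR, R. (2021). A direct comparison between the mixing time of the interchange process with "few" particles and independent random walks. Preprint.

[12] HERMON, J. and SALEZ, J. (2021). The interchange process on high-dimensional products. *Ann. Appl. Probab.* **31** 84–98.

[13] LACOIN, H. (2017). The simple exclusion process on the circle has a diffusive cutoff window. *Ann. Inst. H. Poincaré Probab. Statist.* **53**. arXiv:1401.7296.

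[14] LEVIN, D. A. and PERES, Y. (2017). *Markov Chains and Mixing Times*, 2nd ed. Amer. Math. Soc., Providence.

[15] LIGGETT, T. M. (1985). *Interacting Particle Systems*. Springer, New York.

[16] LINIAL, N., SAMORODNITSKY, A. and WIGDERSON, A. (2000). A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents. *Combinatorica* **20** 545–568.

[17] MORRIS, B. (2006). The mixing time for simple exclusion. *Ann. Appl. Probab.* **16** 615–635.

[18] OLIVEIRA, R. I. (2013). Mixing of the symmetric exclusion processes in terms of the corresponding single-particle random walk. *Ann. Probab.* **41** 871–913.

[19] SALEZ, J. (2023). Universality of cutoff for exclusion with reservoirs. *Ann. Probab.* **51** 478–494.

[20] WILSON, D. B. (2004). Mixing times of lozenge tiling and card shuffling Markov chains. *Ann. Appl. Probab.* **14** 274–325.
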